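\documentclass{amsart}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\cd}{cd}

\title[Norm groups over higher local fields]{Norm groups over higher local fields: the Kato--Kuzumaki property at the residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every $n$-dimensional local field has the property $C_1^n$ conjectured by Kato and Kuzumaki, and even Wittenberg's strong form of it: for a proper scheme over such a field, the Euler characteristic of any coherent sheaf annihilates the quotient of the $n$th Milnor $K$-group by the norms from closed points. The case left open by the work of Wittenberg and of Gambardella and Kartas is the $p$-primary part in mixed characteristic with imperfect residue field. We treat it for every henselian discretely valued field whose residue field has finite $p$-degree, with no arithmetic hypothesis on the residue field. The main step is to show that, over a perfectoid field, the $p$-part of the index of a proper scheme divides all coherent Euler characteristics.
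\end{abstract}
\maketitle

\section{Introduction}
In 1986, Kato and Kuzumaki \cite{KK} proposed a diophantine description of the cohomological dimension of a field. For a proper scheme $X$ over a field $F$, let $N_q(X/F)$ be the subgroup of the Milnor $K$-group $K_q(F)$ generated by the norms from the residue fields of the closed points of $X$. The field $F$ is said to be $C_i^q$ if $N_q(X/F')=K_q(F')$ for every finite extension $F'/F$ and every hypersurface $X\subset\mathbb{P}^N_{F'}$ of degree $d$ with $d^i\leq N$. Their conjecture is that $F$ is $C_i^q$ exactly when its dimension is at most $i+q$.

Merkurjev \cite{merkurjev} and Colliot-Th\'el\`ene and Madore \cite{CTM} showed that this fails for certain fields built as infinite towers of function fields, so the question is now asked of the fields that occur in arithmetic. Prominent among these are the $n$-dimensional local fields, which have dimension $n+1$ and should therefore be $C_1^n$. For a long time this was unknown even for $\mathbb{Q}_p$, except for hypersurfaces of prime degree.

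Wittenberg \cite{wittenberg} proved that $p$-adic fields are $C_1^1$. Building on his work with Esnault and Levine \cite{ELW}, he also introduced a property better suited to induction. The field $F$ is \emph{strongly $C_1^q$} if, for every finite extension $F'/F$, every proper $F'$-scheme $X$ and every coherent sheaf $E$ on $X$, the integer $\chi(X,E)$ annihilates $K_q(F')/N_q(X/F')$. It is \emph{strongly $C_1^q$ at $\ell$} if this holds after tensoring with $\mathbb{Z}_{(\ell)}$. The interest of the notion lies in the following transition theorem.

\begin{theorem}[{Wittenberg \cite[Th\'eor\`eme 4.2]{wittenberg}}]\label{transition}
Let $R$ be an excellent henselian discrete valuation ring with fraction field $K$ and residue field $k$, and let $\ell$ be a prime invertible in $R$. If $k$ is strongly $C_1^q$ at $\ell$, then $K$ is strongly $C_1^{q+1}$ at $\ell$.\footnote{The original statement also asks that $k$ be $C_0^{q+1}$. This is superfluous, see the introduction of \cite{GK}, and it holds in any case for the fields to which we apply the theorem.}
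\end{theorem}

The proof uses Gabber's alterations of degree prime to $\ell$, which are not available when $\ell$ is the residue characteristic. Gambardella and Kartas recently got past this difficulty for two families of fields, using the model theory of tame valued fields.

\begin{theorem}[Gambardella--Kartas \cite{GK}]\label{GKtheorem}
The field $\mathbb{Q}_p$ is strongly $C_1^1$. The fields $\mathbb{F}_p((t_1))\cdots((t_n))$ and $\mathbb{Q}_p((t_1))\cdots((t_{n-1}))$ are $C_1^n$.
\end{theorem}

In both families, the characteristic changes at most over the finite residue field. Two questions remain.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item Are the other $n$-dimensional local fields $C_1^n$? These are the ones for which the characteristic changes over an imperfect field, the first example being $\mathbb{Q}_p\{\!\{t\}\!\}$, with residue field $\mathbb{F}_p((t))$.
\item What takes the place of Theorem \ref{transition} when $\ell$ is the residue characteristic?
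\end{enumerate}

Our first result answers (1) completely.

\begin{theorem}\label{main}
Every $n$-dimensional local field is strongly $C_1^n$. In particular, it is $C_1^n$.
\end{theorem}

It is deduced from the following answer to (2), in which the hypothesis on the residue field is reduced to a bound on its imperfection. Recall that a field $k$ of characteristic $p$ has \emph{$p$-degree} $r$ if $[k:k^p]=p^r$.

\begin{theorem}\label{residue}
Let $p$ be a prime and $r\geq 0$ an integer.
\begin{enumerate}[label=\normalfont(\roman*)]
\item A field of characteristic $p$ and $p$-degree $r$ is strongly $C_1^r$ at $p$.
\item A henselian discretely valued field of characteristic 0, whose residue field has characteristic $p$ and $p$-degree $r$, is strongly $C_1^{r+1}$ at $p$.
\end{enumerate}
\end{theorem}

Part (i) is elementary, and the substance is in (ii). It shows that the conclusion of Theorem \ref{transition} holds for $\ell=p$ in mixed characteristic as soon as $k$ has $p$-degree at most $q$. The exponent $r+1$ is in general the best possible (Corollary \ref{sharp}).

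To prove (ii), we adjoin all $p$-power roots of a uniformizer and of a lifted $p$-basis, find a zero-cycle over the resulting field, and come back down by the norm. The zero-cycle is provided by the next theorem. The \emph{index} $\ind(X)$ of a proper scheme $X$ over a field is the nonnegative generator of the group of degrees of its zero-cycles.

\begin{theorem}\label{perfectoid}
Let $K$ be a henselian valued field of rank one and mixed characteristic $(0,p)$ whose completion is perfectoid. For every proper $K$-scheme $X$ and every coherent sheaf $E$ on $X$, the index of $X$ divides $\chi(X,E)$ in $\mathbb{Z}_{(p)}$.
\end{theorem}

Here the residue field is an arbitrary perfect field, and $K$ may have extensions with defect. On both counts the result lies outside the scope of \cite[Theorem C]{GK}, which concerns tame fields with divisible value group and strongly $C_1^0$ residue field.

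Several ingredients of the proof are borrowed. The use of Kummer towers to produce norms follows \cite{GK}. The passage from points on all models to a point over a tame field is due to Kartas \cite{kartas} and Gambardella--Kartas \cite{GK}, and rests on a theorem of Kuhlmann \cite{kuhlmann}. That an ultrapower of a perfectoid field is tame for a suitable coarsening of its valuation was found by Jahnke and Kartas \cite{JK}. The residue field of this coarsening is no simpler than the field we started from, so a transfer principle seems to gain nothing from it. Our point is that it is perfect of characteristic $p$, and that at the prime $p$ nothing more is needed, because the Frobenius morphism acts on coherent sheaves.

We do not treat the properties $C_i^{n+1-i}$ for $i\geq 2$. Nor do we settle the conjecture of \cite{ELW} that the index divides the Euler characteristic over a henselian \emph{discretely} valued field with algebraically closed residue field (see Remark \ref{limits}).\\

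The paper is arranged as follows.

In \S\ref{normsection}, we collect the formal properties of norm groups and Euler characteristics, and bound the $p$-part of the index over a perfect field (Proposition \ref{frobenius}).

In \S\ref{perfectoidsection}, we find rational points over valued fields that have only unramified extensions (Proposition \ref{point}). We then deduce Theorem \ref{perfectoid} by means of ultrapowers and symmetric powers.

In \S\ref{localsection}, we show that the relevant Milnor $K$-groups are generated by universal norms from perfect or perfectoid towers (Proposition \ref{generation}), and prove Theorems \ref{residue} and \ref{main}. We end with an application to rationally connected varieties and with the optimality of the exponent.

\subsection{Conventions}\label{conventions}
The letters $p$ and $\ell$ denote primes. A field is \emph{$p$-special} if the degree of each of its finite extensions is a power of $p$. The valuation ring of a valued field $K$ is written $\mathcal{O}_K$. A finite extension of henselian valued fields is \emph{unramified} if the residue extension is separable and has the same degree.

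An \emph{$n$-dimensional local field} is a field $F_n$ for which there are fields $F_{n-1},\dots,F_0$ such that $F_0$ is finite and each $F_j$ with $j\geq 1$ is complete for a discrete valuation with residue field $F_{j-1}$.

We write $K_q$ for Milnor $K$-theory, and use the transitivity of its norm maps and the projection formula without comment \cite[Chapter 7]{GS}. For a proper scheme $Z$ over a field, $\chi(Z)$ stands for $\chi(Z,\mathcal{O}_Z)$. The empty scheme has index 0.

\section{Norm groups and the index}\label{normsection}
Let $F$ be a field and $X$ a proper $F$-scheme.

\subsection{Basic properties}
By transitivity of the norm, $N_q(X/F)$ contains the norms from every finite extension $L/F$ such that $X(L)\neq\emptyset$.

\begin{proposition}\label{basic}
\begin{enumerate}[label=\normalfont(\roman*)]
\item If $F'/F$ is finite, the norm maps $N_q(X_{F'}/F')$ into $N_q(X/F)$.
\item We have $\ind(X)K_q(F)\subset N_q(X/F)$.
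\item If $F'/F$ is algebraic, then $\ind(X_{F'})=\ind(X_{F''})$ for every sufficiently large finite subextension $F''/F$. If all finite subextensions have degree prime to $\ell$, then $\ind(X)$ and $\ind(X_{F'})$ have the same $\ell$-adic valuation.
\item An integer that annihilates $(K_q(F)/N_q(X/F))\otimes\mathbb{Z}_{(\ell)}$ also annihilates the corresponding group in degree $q+1$.
\item If $F$ is strongly $C_1^q$ at every prime, then it is strongly $C_1^q$. If it is strongly $C_1^q$, then it is $C_1^q$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assertion (i) is transitivity. The projection formula gives (ii). It also gives $N_q(X/F)\cdot K_1(F)\subset N_{q+1}(X/F)$, whence (iv). For (iii), a zero-cycle on $X_{F'}$ is defined over a finite subextension, and for any finite subextension $F''$ we have
\[ \ind(X_{F'})\mid\ind(X_{F''})\mid\ind(X)\mid[F'':F]\ind(X_{F''}). \]
The first assertion of (v) is clear. The second holds because a hypersurface $X\subset\mathbb{P}^N$ of degree $d\leq N$ has $\chi(X)=1$.
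\end{proof}

Let $I_d(X)\subset\mathbb{Z}$ be the subgroup generated by the integers $\chi(X,E)$, for $E$ coherent with support of dimension at most $d$. Thus $I_{-1}(X)=0$ and $I_0(X)=\ind(X)\mathbb{Z}$. The following d\'evissage is standard, cf. \cite{ELW,wittenberg}.

\begin{lemma}\label{devissage}
Let $Z\subset X$ be an integral closed subscheme of dimension $d$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item If $E$ is a coherent sheaf on $Z$ of generic rank $m$, then $\chi(Z,E)\equiv m\chi(Z)$ modulo $I_{d-1}(X)$.
\item If $Z'\to Z$ is proper and birational with $Z'$ integral, then $\chi(Z')\equiv\chi(Z)$ modulo $I_{d-1}(X)$.
\end{enumerate}
Moreover, for every $d$, the group $I_d(X)$ is generated by the integers $\chi(W)$ with $W\subset X$ integral and closed of dimension at most $d$. It is also generated by the integers $\chi(W')$ with $W'$ integral and projective of dimension at most $d$ and admitting an $F$-morphism to $X$.
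\end{lemma}
\begin{proof}
In the Grothendieck group of coherent sheaves, the class of a sheaf supported in dimension at most $d$ is congruent, modulo sheaves supported in smaller dimension, to $\sum m_W[\mathcal{O}_W]$. Here $W$ runs over the $d$-dimensional components of the support and $m_W$ is the length at the generic point of $W$. This gives (i) and the first set of generators. For (ii), apply (i) to the direct images of $\mathcal{O}_{Z'}$, which have generic rank 1 in degree 0 and generic rank 0 in higher degrees. The last assertion follows from (ii) and Chow's lemma, by induction on $d$.
\end{proof}

\subsection{The index over a perfect field}
The Frobenius morphism is a familiar substitute for the $p$th Adams operation in characteristic $p$; see for instance Haution \cite{haution}, where it is used to prove integrality statements of this kind. We need only the following simple instance, for which we claim no originality.

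\begin{proposition}\label{frobenius}
If $F$ is perfect of characteristic $p$, then $\ind(X)$ divides $\chi(X,E)$ in $\mathbb{Z}_{(p)}$ for every coherent sheaf $E$ on $X$.
\end{proposition}
\begin{proof}
Let $Z\subset X$ be an integral closed subscheme of dimension $d>0$, and let $\Phi:Z\to Z$ be its absolute Frobenius. As $F$ is perfect, $\Phi$ is finite and $\Phi_*\mathcal{O}_Z$ has generic rank $[F(Z):F(Z)^p]=p^d$. The $F$-vector space $H^i(Z,\Phi_*\mathcal{O}_Z)$ is $H^i(Z,\mathcal{O}_Z)$ with the scalar action twisted by an automorphism of $F$, so the two have the same dimension. By Lemma \ref{devissage} (i),
\[ \chi(Z)=\chi(Z,\Phi_*\mathcal{O}_Z)\equiv p^d\chi(Z)\mod I_{d-1}(X). \]
Since $1-p^d$ is a unit of $\mathbb{Z}_{(p)}$, we obtain $I_d(X)\otimes\mathbb{Z}_{(p)}=I_{d-1}(X)\otimes\mathbb{Z}_{(p)}$ for every $d>0$. All these groups are therefore equal to $\ind(X)\mathbb{Z}_{(p)}$.
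\end{proof}

\section{Perfectoid fields}\label{perfectoidsection}
In this section we carry Proposition \ref{frobenius} over to characteristic 0.

\subsection{Fields without ramification}
\begin{definition}
A valued field, of arbitrary rank, is \emph{without ramification} if it is henselian and all of its finite extensions are unramified.
\end{definition}

Such a field is tame in the sense of \cite{kuhlmann}. By adjoining roots of its elements, one sees that its value group is divisible and its residue field is perfect.

Recall that a structure is \emph{existentially closed} in an extension if every existential sentence with parameters in the former that holds in the latter already holds in the former. For example, if a field $F$ is existentially closed in $L$, then an $F$-scheme of finite type with an $L$-point has an $F$-point. We will use the following result.

\begin{theorem*}[{Kuhlmann \cite[Theorem 1.4]{kuhlmann}}]
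Let $F\subset L$ be an extension of valued fields with $F$ tame. If the ordered value group and the residue field of $F$ are existentially closed in those of $L$, then $F$ is existentially closed in $L$.
\end{theorem*}

In view of Proposition \ref{frobenius}, the next statement can be deduced from \cite[Theorem C]{GK}. We give a direct proof, along the lines of \cite{kartas,GK}.

\begin{proposition}\label{point}
Let $F$ be a $p$-special valued field without ramification, of mixed characteristic $(0,p)$. If $Y$ is a projective $F$-scheme and $\chi(Y)$ is prime to $p$, then $Y(F)\neq\emptyset$.
\end{proposition}
\begin{proof}
Write $\mathcal{O}=\mathcal{O}_F$ and let $\kappa$ be the residue field. It is perfect, and it is $p$-special because its finite extensions lift to extensions of $F$ of the same degree.

By Lemma \ref{devissage}, there is an integral closed subscheme $Z\subset Y$ with $\chi(Z)$ prime to $p$. Choose one of minimal dimension $d$, so that $I_{d-1}(Y)\subset p\mathbb{Z}$. Let $L=F(Z)$ and fix an embedding $Z\subset\mathbb{P}^N_F$. A finite subset $\lambda\subset L$ defines a morphism
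\[ \Spec(L)\to\mathbb{P}^N_{\mathcal{O}}\times_{\mathcal{O}}(\mathbb{P}^1_{\mathcal{O}})^{\lambda}. \]
Let $\mathcal{Z}_\lambda$ be the closure of its image, with the reduced structure. It is an integral projective $\mathcal{O}$-scheme with function field $L$.

\begin{lemma}\label{models}
The special fibre of $\mathcal{Z}_\lambda$ has a $\kappa$-point.
\end{lemma}
\begin{proof}
The generic fibre of $\mathcal{Z}_\lambda$ maps properly and birationally to $Z$. By Lemma \ref{devissage} (ii), its Euler characteristic is congruent to $\chi(Z)$ modulo $p$. The scheme $\mathcal{Z}_\lambda$ is torsion free over the valuation ring $\mathcal{O}$, hence flat, and hence of finite presentation \cite[I, 3.4.7]{RG}. All its fibres therefore have the same Euler characteristic. By Proposition \ref{frobenius}, the special fibre has a closed point of degree prime to $p$. As $\kappa$ is $p$-special, this point is rational.
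\end{proof}

Choose such a point $z_\lambda$ for each $\lambda$. For $f\in\lambda$, let $f(z_\lambda)\in\kappa\cup\{\infty\}$ be its image in the factor $\mathbb{P}^1$ indexed by $f$. If $f(z_\lambda)\neq\infty$, then $f$ belongs to the local ring $\mathcal{O}_{\mathcal{Z}_\lambda,z_\lambda}\subset L$ and $f(z_\lambda)$ is its residue class. Otherwise, $1/f$ belongs to the maximal ideal of that ring.

On the set of finite subsets of $L$, choose an ultrafilter containing all the sets $\{\lambda:\lambda\supset\lambda_0\}$, and let $\kappa'$ be the corresponding ultrapower of $\kappa$. For $f\in L$, the value $f(z_\lambda)$ is defined for almost all $\lambda$, so we obtain a map
\[ \varphi:L\to\kappa'\cup\{\infty\},\qquad f\mapsto(f(z_\lambda))_\lambda. \]
Put $V=\varphi^{-1}(\kappa')$. If $f,g\in V$, then $f$ and $g$ lie in $\mathcal{O}_{\mathcal{Z}_\lambda,z_\lambda}$ for almost all $\lambda$. Hence $V$ is a subring of $L$ and $\varphi:V\to\kappa'$ is a homomorphism. If $f\notin V$, then $1/f\in V$ and $\varphi(1/f)=0$. So $V$ is a valuation ring of $L$ with maximal ideal $\ker\varphi$. The restriction of $\varphi$ to $\mathcal{O}$ is the reduction map $\mathcal{O}\to\kappa\subset\kappa'$, so $V$ dominates $\mathcal{O}$ and $V\cap F=\mathcal{O}$.

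The residue field of $V$ embeds over $\kappa$ into an ultrapower of $\kappa$, so $\kappa$ is existentially closed in it. The value group of $F$ is divisible, and it is nonzero because $p$ is not a unit. It is therefore existentially closed in every ordered abelian group containing it, by the model completeness of the theory of nonzero divisible ordered abelian groups. Kuhlmann's theorem now shows that $F$ is existentially closed in $L$. Since $Y(L)\neq\emptyset$, we conclude that $Y(F)\neq\emptyset$.
\end{proof}

\subsection{Ultrapowers}
Call a valued field $K$ \emph{preperfectoid} if it satisfies the hypotheses of Theorem \ref{perfectoid}. Explicitly, $K$ has mixed characteristic $(0,p)$, it is henselian for a nondiscrete valuation $v:K^*\to\mathbb{R}$, and the Frobenius of $\mathcal{O}_K/p$ is surjective.

\begin{lemma}\label{purity}
Let $K$ be preperfectoid.
\begin{enumerate}[label=\normalfont(\roman*)]
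\item Every algebraic extension of $K$ is preperfectoid.
\item If $L/K$ has finite degree $n$ and $\varepsilon>0$, there is a $K$-basis $e_1,\dots,e_n\in\mathcal{O}_L$ of $L$ such that $v(\det(\Tr_{L/K}(e_ie_j)))<\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $K$ is henselian of characteristic 0, the completion of a finite extension $L$ is $L\otimes_K\widehat{K}$. Completion does not change $\mathcal{O}_L/p$, and the condition in (ii) is open in the $e_i$. So for finite extensions we may assume $K$ complete. Then $L$ is perfectoid and $\mathcal{O}_L$ is almost finite \'etale over $\mathcal{O}_K$ (\cite[Theorem 3.7, Proposition 5.23]{scholze}, cf. \cite[\S 6.6]{GR}). This gives (i), after passing to a union.

For (ii), write $M^\vee$ for the dual of a submodule $M\subset L$ under the trace form, and let $\varpi\neq 0$ be in the maximal ideal of $\mathcal{O}_K$. As $\mathcal{O}_L$ is almost finite \'etale, we have $\varpi\mathcal{O}_L^\vee\subset\mathcal{O}_L$, and there is a finitely generated submodule $M$ with $\varpi\mathcal{O}_L\subset M\subset\mathcal{O}_L$. The module $M$ is free of rank $n$ and
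\[ M^\vee\subset\varpi^{-1}\mathcal{O}_L^\vee\subset\varpi^{-2}\mathcal{O}_L\subset\varpi^{-3}M. \]
Its discriminant thus divides $\varpi^{3n}$, and it suffices to take $v(\varpi)<\varepsilon/3n$.
\end{proof}

The next result is due to Jahnke and Kartas. We recall the argument, which is short.

\begin{proposition}[\cite{JK}]\label{ultrapower}
Let $K$ be preperfectoid and let $F$ be its ultrapower along a nonprincipal ultrafilter on $\mathbb{N}$. Then $F$ carries a valuation of residue characteristic $p$ for which it is without ramification. If $K$ is $p$-special, then so is $F$.
\end{proposition}
\begin{proof}
The ultrapower $v_F$ of $v$ is a henselian valuation on $F$, with values in an ultrapower of $\mathbb{R}$. The infinitesimal values form a convex subgroup. Let $w$ be the coarsening of $v_F$ obtained by dividing by this subgroup, and let $\mathcal{O}_w$ be its valuation ring. A coarsening of a henselian valuation is henselian. Since $v_F(p)$ is not infinitesimal, $w$ has residue characteristic $p$.

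Let $L/F$ be an extension of finite degree $n$. Applying \L o\'s's theorem to the minimal polynomial of a primitive element, we see that $L$ is an ultraproduct of extensions $L_m/K$ of degree $n$. This proves the last assertion.

For each $m$, choose a basis of $L_m$ as in Lemma \ref{purity} (ii) with $\varepsilon=1/(m+1)$. Together these define a basis of $L/F$. Its elements are integral over $\mathcal{O}_w$, as one sees from their characteristic polynomials. Its discriminant has infinitesimal value, so it is a unit of $\mathcal{O}_w$. Let $M$ be the $\mathcal{O}_w$-module spanned by this basis and $B$ the integral closure of $\mathcal{O}_w$ in $L$. Then $M\subset B\subset M^\vee=M$. So $B$ is finite \'etale of rank $n$ over $\mathcal{O}_w$, and $L/F$ is unramified for $w$.
\end{proof}

\begin{corollary}\label{perfectoidpoint}
Let $K$ be preperfectoid and $p$-special. A projective $K$-scheme $Y$ with $\chi(Y)$ prime to $p$ has a $K$-point.
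\end{corollary}
\begin{proof}
Take $F$ as in Proposition \ref{ultrapower}. We have $\chi(Y_F)=\chi(Y)$, so $Y(F)\neq\emptyset$ by Proposition \ref{point}. By \L o\'s's theorem, $Y(K)\neq\emptyset$.
\end{proof}

\subsection{Proof of Theorem \ref{perfectoid}}
If there is a $K$-morphism $Z\to X$, then $\ind(X)$ divides $\ind(Z)$. By the last assertion of Lemma \ref{devissage}, it is therefore enough to show that $\ind(Z)$ divides $\chi(Z)$ in $\mathbb{Z}_{(p)}$ for every projective $K$-scheme $Z$. We may replace $K$ by the fixed field of a Sylow pro-$p$ subgroup of its absolute Galois group. This changes neither $\chi(Z)$ nor the $p$-part of $\ind(Z)$ (Proposition \ref{basic} (iii)), and $K$ remains preperfectoid (Lemma \ref{purity} (i)). So assume that $K$ is $p$-special.

There is nothing to prove if $\chi(Z)=0$. Otherwise, write $\chi(Z)=p^eu$ with $u$ prime to $p$. The symmetric power $\Sym^mZ=Z^m/\mathfrak{S}_m$ is a projective $K$-scheme. In characteristic 0, the cohomology of its structure sheaf is the $m$th graded symmetric power of $H^*(Z,\mathcal{O}_Z)$, by the K\"unneth formula. This gives Macdonald's formula (cf. \cite{macdonald})
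\begin{equation}\label{symmetric}
\sum_{m\geq 0}\chi(\Sym^mZ)\,t^m=(1-t)^{-\chi(Z)}.
\end{equation}
Modulo $p$, the right hand side of (\ref{symmetric}) equals $(1-t^{p^e})^{-u}$. Hence
\[ \chi(\Sym^{p^e}Z)\equiv u\not\equiv 0\mod p. \]
By Corollary \ref{perfectoidpoint}, $\Sym^{p^e}Z$ has a $K$-point. This is a Galois-invariant effective zero-cycle of degree $p^e$ on $Z_{\overline{K}}$, and it descends to $Z$ since $K$ is perfect. So $\ind(Z)$ divides $p^e$.\qed

\section{Higher local fields}\label{localsection}
We now pass from the index to norm groups.

\subsection{Universal norms}
\begin{definition}
Let $F=F_0\subset F_1\subset\cdots$ be a tower of finite extensions with union $F_\infty$. An element of $K_q(F)$ is a \emph{universal norm from $F_\infty$} if it is a norm from every $F_m$.
\end{definition}

Let $a_1,\dots,a_q\in F^*$. In an algebraic closure of $F$, choose elements $\alpha_{i,m}$ such that
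\[ \alpha_{i,0}=-a_i,\qquad\alpha_{i,m+1}^p=\alpha_{i,m}. \]
We call the fields $F_m=F(\alpha_{1,m},\dots,\alpha_{q,m})$ a \emph{Kummer tower} for $(a_1,\dots,a_q)$. The sign is there to make the next lemma valid for $p=2$.

\begin{lemma}\label{kummer}
If $[F_m:F]=p^{mq}$ for all $m$, then $\{a_1,\dots,a_q\}$ is a universal norm from $F_\infty$.
\end{lemma}
\begin{proof}
Fix $m$, and put $\alpha_i=\alpha_{i,m}$ and $F^{(i)}=F(\alpha_1,\dots,\alpha_i)$. The hypothesis forces each step $F^{(i)}/F^{(i-1)}$ to have degree $p^m$. So the minimal polynomial of $\alpha_i$ over $F^{(i-1)}$ is $T^{p^m}+a_i$, and the norm of $-\alpha_i$ is $a_i$. By the projection formula, the norm of this step sends
\[ \{-\alpha_1,\dots,-\alpha_i,a_{i+1},\dots,a_q\}\quad\text{to}\quad\{-\alpha_1,\dots,-\alpha_{i-1},a_i,\dots,a_q\}. \]
Hence $\{a_1,\dots,a_q\}$ is the norm of $\{-\alpha_1,\dots,-\alpha_q\}\in K_q(F_m)$.
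\end{proof}

\begin{lemma}\label{tensors}
Let $G$ be an abelian group and $\theta:G\to W$ a homomorphism to a vector space of finite dimension $r$, whose image spans $W$. Then $G^{\otimes r}$ is generated by the tensors $g_1\otimes\cdots\otimes g_r$ for which $\theta(g_1),\dots,\theta(g_r)$ is a basis of $W$.
\end{lemma}
\begin{proof}
Write $G$ multiplicatively. Consider a tensor $g_1\otimes\cdots\otimes g_r$, and let $j$ be maximal such that $\theta(g_1),\dots,\theta(g_j)$ are linearly independent. Let $U$ be their span. If $j<r$, then $\theta(g_{j+1})\in U$, and there is $h\in G$ with $\theta(h)\notin U$. Neither factor of $g_{j+1}=(g_{j+1}h)\cdot h^{-1}$ is mapped into $U$. So our tensor is a sum of two tensors with a larger value of $j$, and we conclude by descending induction.
\end{proof}

Let $k$ be a field of characteristic $p$ and $p$-degree $r$. The space $\Omega^1_k$ of absolute differentials has dimension $r$ and is spanned by the image of $\dlog:k^*\to\Omega^1_k$. Elements $b_1,\dots,b_r\in k^*$ form a $p$-basis if and only if the $\dlog(b_i)$ form a basis of $\Omega^1_k$. In that case the $-b_i$ also form a $p$-basis, and their $p^m$th roots generate the extension $k^{1/p^m}/k$, which has degree $p^{mr}$.

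\begin{proposition}\label{generation}
\begin{enumerate}[label=\normalfont(\roman*)]
\item If $F$ has characteristic $p$ and $p$-degree $r$, then $K_r(F)$ is generated by universal norms from the perfect closure of $F$.
\item Let $F$ be a henselian discretely valued field of characteristic 0, whose residue field $k$ has characteristic $p$ and $p$-degree $r$. Then $K_{r+1}(F)$ is generated by universal norms from preperfectoid algebraic extensions of $F$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i), apply Lemma \ref{tensors} to $\dlog:F^*\to\Omega^1_F$. It shows that $K_r(F)$ is generated by the symbols of $p$-bases. The Kummer tower of a $p$-basis is $F_m=F^{1/p^m}$, and Lemma \ref{kummer} applies.

For (ii), let $\pi$ be a uniformizer. Since $\{\pi,\pi\}=\{\pi,-1\}$, the group $K_{r+1}(F)$ is generated by the symbols $\{\pi,u_1,\dots,u_r\}$ and
\[ \{u_0,u_1,\dots,u_r\}=\{u_0\pi,u_1,\dots,u_r\}-\{\pi,u_1,\dots,u_r\}, \]
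where the $u_i$ are units. If we allow $\pi$ to range over all uniformizers, the symbols of the first kind are thus enough. Applying Lemma \ref{tensors} to the composite $\mathcal{O}_F^*\to k^*\to\Omega^1_k$, we may further require that $u_1,\dots,u_r$ lift a $p$-basis of $k$.

Fix such a symbol and let $(F_m)$ be a Kummer tower for $(\pi,u_1,\dots,u_r)$. Denote the chosen $p^m$th roots of $-\pi$ and $-u_i$ by $\pi_m$ and $\beta_{i,m}$. The finite free $\mathcal{O}_F$-algebra
\[ \mathcal{O}_F[T_1,\dots,T_r]/(T_1^{p^m}+u_1,\dots,T_r^{p^m}+u_r) \]
reduces modulo $\pi$ to the field $k^{1/p^m}$. It is therefore a discrete valuation ring with uniformizer $\pi$, and $T^{p^m}+\pi$ is an Eisenstein polynomial over it. It follows that
\[ [F_m:F]=p^{m(r+1)},\qquad\mathcal{O}_{F_m}=\mathcal{O}_F[\pi_m,\beta_{1,m},\dots,\beta_{r,m}], \]
and that $\pi_m$ is a uniformizer of $F_m$. By Lemma \ref{kummer}, our symbol is a universal norm from $F_\infty$.

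It remains to see that $F_\infty$ is preperfectoid. It is henselian, with value group $\mathbb{Z}[1/p]$. The $p$th powers in $\mathcal{O}_{F_\infty}/p$ form a subring, which contains the classes of all the $\pi_m$ and $\beta_{i,m}$. So we need only check that it contains the image of $\mathcal{O}_F$. By the definition of a $p$-basis, every element of $\mathcal{O}_F$ is congruent modulo $\pi$ to a sum of terms $c^p\prod_i(-u_i)^{n_i}$ with $c\in\mathcal{O}_F$ and $0\leq n_i<p$. Iterating finitely many times, we find that it is congruent modulo $p$ to a sum of terms
\[ c^p(-\pi)^j\prod_i(-u_i)^{n_i}=\Big(c\,\pi_1^j\prod_i\beta_{i,1}^{n_i}\Big)^p, \]
as required.
\end{proof}

\subsection{Proof of Theorem \ref{residue}}
Let $F$ be a field as in the theorem. Put $q=r$ in case (i) and $q=r+1$ in case (ii). The $p$-degree of a field is unchanged by finite extensions, so every finite extension of $F$ satisfies the same hypotheses as $F$. It is thus enough to consider a proper scheme $X$ over $F$ itself, with a coherent sheaf $E$. Put $\chi=\chi(X,E)$.

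By Proposition \ref{generation}, $K_q(F)$ is generated by elements $s$ that are universal norms from a field $F_\infty=\bigcup F_m$, depending on $s$, which is either perfect of characteristic $p$ or preperfectoid. Fix such an $s$. By Proposition \ref{frobenius} in the first case and Theorem \ref{perfectoid} in the second, there is an integer $c$ prime to $p$ such that $\ind(X_{F_\infty})$ divides $c\chi$. By Proposition \ref{basic} (iii), $\ind(X_{F_m})$ divides $c\chi$ for some $m$.

Choose $s_m\in K_q(F_m)$ with norm $s$. By Proposition \ref{basic} (ii), $c\chi s_m$ lies in $N_q(X_{F_m}/F_m)$. By Proposition \ref{basic} (i), its norm $c\chi s$ lies in $N_q(X/F)$. So $\chi$ annihilates a set of generators of $(K_q(F)/N_q(X/F))\otimes\mathbb{Z}_{(p)}$.\qed

\subsection{Proof of Theorem \ref{main}}
Let $F_n,\dots,F_0$ be as in \S\ref{conventions}, and let $p$ be the characteristic of $F_0$. By Proposition \ref{basic} (v), it suffices to show that $F_n$ is strongly $C_1^n$ at each prime $\ell$.

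We first recall from \cite{wittenberg} why a finite field $k$ is strongly $C_1^0$. If $Z$ is a normal integral proper $k$-scheme, it is geometrically integral over $k'=H^0(Z,\mathcal{O}_Z)$. The Lang--Weil estimates give $\ind(Z)=[k':k]$, and this integer divides $\chi(Z)$. The general case follows by applying Lemma \ref{devissage} to normalizations. We may thus assume $n\geq 1$.

If $\ell\neq p$, then $\ell$ is invertible in the valuation ring of each $F_j$, and $n$ applications of Theorem \ref{transition} give the result.

Now let $\ell=p$, and let $j\leq n$ be the largest integer such that $F_{j-1}$ has characteristic $p$. By Cohen's structure theorem, $F_{j-1}\simeq F_0((t_1))\cdots((t_{j-1}))$, which has $p$-degree $j-1$. If $F_j$ also has characteristic $p$, then $j=n$, the field $F_n$ has $p$-degree $n$, and Theorem \ref{residue} (i) applies. Otherwise, $F_j$ is strongly $C_1^j$ at $p$ by Theorem \ref{residue} (ii). The fields $F_{j+1},\dots,F_n$ have residue characteristic 0, so $n-j$ applications of Theorem \ref{transition} complete the proof.\qed

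\subsection{Application: rationally connected varieties}
The strong form of Theorem \ref{main} applies to many varieties besides hypersurfaces.

\begin{corollary}
Let $K$ be an $n$-dimensional local field. We have $N_n(X/K)=K_n(K)$ in each of the following cases:
\begin{enumerate}[label=\normalfont(\alph*)]
\item $X\subset\mathbb{P}^N_K$ is a complete intersection, possibly singular, of multidegree $(d_1,\dots,d_c)$ with $d_1+\cdots+d_c\leq N$
\item $X$ is smooth, proper and geometrically connected, and $H^i(X,\mathcal{O}_X)=0$ for all $i>0$
\item $K$ has characteristic 0 and $X$ is smooth, proper and geometrically rationally connected.
\end{enumerate}
\end{corollary}
\begin{proof}
In each case $\chi(X)=1$. For (a) this follows from the Koszul complex, and (c) is a special case of (b).
\end{proof}

\subsection{Application: the optimal exponent}
For $k$ of characteristic $p$, let $H^{r+1}_p(k)$ denote Kato's group, the cokernel of the Artin--Schreier operator $\Omega^r_k\to\Omega^r_k/d\Omega^{r-1}_k$. It is nonzero when $k$ is an $r$-dimensional local field. We say that a field is \emph{$C_1^q$ at $p$} if the equalities defining $C_1^q$ hold after tensoring with $\mathbb{Z}_{(p)}$.

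\begin{corollary}\label{sharp}
Let $K$ be a complete discretely valued field of characteristic 0, whose residue field $k$ has characteristic $p$ and $p$-degree $r$. If $H^{r+1}_p(k)\neq 0$, the following are equivalent:
\begin{enumerate}[label=\normalfont(\roman*)]
\item $K$ is strongly $C_1^q$ at $p$
\item $K$ is $C_1^q$ at $p$
\item $\cd_p(K)\leq q+1$.
\end{enumerate}
\end{corollary}
\begin{proof}
We use two results of Kato \cite{kato}. The first is that $\cd_p(K)=r+2$ under our hypotheses. The second is that lifting followed by cup product with a uniformizer $\pi$ defines an injection
\[ H^{r+1}_p(k)\to H^{r+2}(K,\mu_p^{\otimes(r+1)}). \]
So (iii) means that $q\geq r+1$, and it implies (i) by Theorem \ref{residue} and Proposition \ref{basic} (iv). Clearly (i) implies (ii). By Proposition \ref{basic} (iv) again, it remains to show that $K$ is not $C_1^r$ at $p$.

Choose a form $a\dlog(b_1)\wedge\cdots\wedge\dlog(b_r)$ with nonzero class in $H^{r+1}_p(k)$. Let $u_i\in\mathcal{O}_K^*$ lift $b_i$, and let $\psi\in H^1(K,\mathbb{Z}/p)$ be the unramified character defined by $T^p-T=a$. Let $A$ be the cyclic algebra $(\psi,\pi)$ of degree $p$, with class $\alpha\in H^2(K,\mu_p)$. Then $\alpha\cup\{u_1,\dots,u_r\}\neq 0$.

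The reduced norm of $A$ defines a hypersurface $X\subset\mathbb{P}_K^{p^2-1}$ of degree $p$. If $X(L)\neq\emptyset$, then $A_L$ is not a division algebra, so it is split because its degree is prime. By the projection formula, cup product with $\alpha$ vanishes on $N_r(X/K)$. Hence $K_r(K)/N_r(X/K)$ has a nonzero quotient killed by $p$.
\end{proof}

\begin{remark}\label{limits}
When $H^{r+1}_p(k')=0$ for all finite extensions $k'/k$, one has $\cd_p(K)=r+1$, and one may ask whether $K$ is strongly $C_1^r$ at $p$. For $k$ algebraically closed, this is the open part of the conjecture of \cite{ELW}. Our method does not reach it: the towers of Proposition \ref{generation} use roots of $r+1$ elements, and a symbol of length $r$ provides only $r$ of them.
\end{remark}

\end{document}
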